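\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\rn{{\rr^n}}
\def\zz{{\mathbb Z}}
\def\cd{{\mathcal D}}
\def\cm{{\mathcal M}}
\def\boz{\Omega}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\ball{{\rm ball}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Criteria for Sobolev and Haj\l asz-Sobolev Extension Domains
below the Critical Exponent
\footnotetext{\noindent 2020 {\it Mathematics Subject Classification:} 46E35
\endgraf {\it Key words and phrases:} extension domain, John domain,
Gromov hyperbolic domain, inner distance, Haj\l asz-Sobolev space,
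Poincar\'e inequality}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
\noindent{\bf Abstract}\quad
We characterize subcritical Sobolev extension domains in every dimension $n\ge2$.
For $p\in(1,n)$, a bounded Gromov hyperbolic domain, such as a quasiconformal image
of a ball, is a $W^{1,p}$-extension domain if and only if it is a John domain
whose inner distance satisfies an explicit integral condition.
With $sp$ in place of $p$, the same criterion describes Haj\l asz-Sobolev extension
for all $s\in(0,1]$ and $p\in(n/(n+s),n/s)$.
An arbitrary bounded domain is a $W^{1,p}$-extension domain if and only if it
supports the Sobolev-Poincar\'e imbedding and the set where local Poincar\'e
inequalities fail has, in a quantitative sense, dimension less than $n-p$.
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

A bounded domain from which Sobolev functions can be extended to $\rn$ inherits
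the Sobolev imbedding. The slit disk shows that the converse is false.
In this paper we determine what must be added to the imbedding in order to obtain
extension when the exponent is below the critical one. We work with the spaces of
Haj\l asz \cite{h96}, in the fractional form due to Yang \cite{y03} and the
localized form due to Koskela and Saksman \cite{ks08}.

Throughout, $\boz$ is a bounded domain of $\rn$ with $n\ge2$. We write
$d(x)\equiv\dist(x,\partial\boz)$ and $\boz(x,r)\equiv\boz\cap B(x,r)$.
Given $s\in(0,1]$ and a measurable function $u$ on $\boz$, a measurable function
$g\ge0$ belongs to $\cd^s(u)$ if
\begin{equation}\label{e1.1}
|u(x)-u(y)|\le|x-y|^s[g(x)+g(y)]
\end{equation}
for all $x,y\in\boz$ outside a null set. It belongs to $\cd^s_\ball(u)$ if this
holds for those pairs with $|x-y|<d(x)/2$.

\begin{defn}\label{d1.1}
For $s\in(0,1]$ and $p\in(0,\infty)$, the spaces $\dot M^{s,p}(\boz)$ and
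$\dot M^{s,p}_\ball(\boz)$ are defined by the finiteness of
$$\|u\|_{\dot M^{s,p}(\boz)}\equiv\inf_{g\in\cd^s(u)}\|g\|_{L^p(\boz)}
\quad\text{and}\quad
\|u\|_{\dot M^{s,p}_\ball(\boz)}\equiv\inf_{g\in\cd^s_\ball(u)}\|g\|_{L^p(\boz)},$$
respectively. On $\rn$ the two definitions agree.
\end{defn}

By \cite{h96,ks08}, $\dot M^{1,p}_\ball$ is the homogeneous Sobolev space
$\dot W^{1,p}$ if $p>1$, and the Hardy-Sobolev space $\dot H^{1,p}$ if
$p\in(n/(n+1),1]$. If $X$ is one of these spaces, $\boz$ is an
{\it $X$-extension domain} when every $u\in X(\boz)$ is the restriction of some
$v\in X(\rn)$ with $\|v\|_{X(\rn)}\le C\|u\|_{X(\boz)}$. For bounded domains,
$\dot W^{1,p}$-extension and $W^{1,p}$-extension are equivalent \cite{hk91}.
For $p\in(n/(n+s),n/s)$, we say that $\boz$ supports the
{\it $(pn/(n-ps),p)_s$-{\rm HSP} imbedding} when
\begin{equation}\label{e1.2}
\|u-u_\boz\|_{L^{pn/(n-ps)}(\boz)}\le C\|u\|_{\dot M^{s,p}_\ball(\boz)}
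\end{equation}
for all $u\in\dot M^{s,p}_\ball(\boz)$, where $u_\boz$ is the mean of $u$.
For $s=1<p$ this is the Sobolev-Poincar\'e imbedding.

Consider first the domains that are quasiconformally equivalent to a uniform domain,
the usual substitute in $\rn$ for simply connected planar domains. In this class,
\eqref{e1.2} characterizes John domains. This is due to Bojarski \cite{b88} and
Buckley and Koskela \cite{bk95} for Sobolev spaces, and to Zhou \cite{z1} for all $s$
and $p$ as above. The extension domains in this class are also known when $sp\ge n$.
They are the uniform domains if $sp=n$, and suitable weak cigar domains if $sp>n$;
see \cite{j81,k90,bk96,s10,z2}.

Much less is known about extension when $sp<n$. Zhou \cite{z1} proved that it
implies the second of Gehring's two linear local connectivity conditions, LLC(2).
The first condition may fail: nearby points of an extension domain need not be
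joined by a short curve. Koskela, Rajala and Zhang \cite{krz} settled the case of a
simply connected planar domain with $s=1$ and $p\in(1,2)$. Such a domain is a
$W^{1,p}$-extension domain exactly when any two points $z_1,z_2$ of its complement
are joined in the complement by a curve $\gamma$ with
$\int_\gamma\dist(z,\partial\boz)^{1-p}\,|dz|\le C|z_1-z_2|^{2-p}$.
Their proof uses conformal maps. For $n\ge3$, Garc\'ia-Bravo, Rajala and Takanen
\cite{grt1,grt2} found necessary conditions. In particular, the two-sided boundary
points have Hausdorff dimension less than $n-p$. To our knowledge, no geometric
characterization was available for $n\ge3$, even for quasiconformal images of a ball,
nor in the plane for fractional or Hardy-Sobolev spaces.

Our first theorem gives one. Let $\lambda(x,y)$ be the {\it inner distance}, that is,
the infimum of the lengths of curves joining $x$ and $y$ in $\boz$. For $R>0$ and
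$x\in\boz$, put
$$\rho_R(x)\equiv\inf\{|x-y|:\ y\in\boz,\ \lambda(x,y)>R\},$$
where $\inf\emptyset=\infty$. Thus $\rho_R(x)$ is much smaller than $R$ when a part
of $\boz$ that is far from $x$ within $\boz$ comes close to $x$ in $\rn$.

\begin{thm}\label{t1.1}
Let $s\in(0,1]$ and $p\in(n/(n+s),n/s)$. Assume that $\boz$ is Gromov hyperbolic in
its quasihyperbolic metric or, more generally, has the two-point separation property
of Definition \ref{d2.2}. Then the following are equivalent:

(i) $\boz$ is an $\dot M^{s,p}_\ball$-extension domain;

(ii) $\boz$ is a John domain and there is a constant $C$ such that
\begin{equation}\label{e1.3}
\int_{\boz(z,R)}\frac{dx}{\rho_R(x)^{sp}}\le CR^{n-sp}
\qquad\text{for all } z\in\rn,\ R>0;
\end{equation}

(iii) $\boz$ is a John domain and there are constants $\alpha>sp$ and $C$ such that
\begin{equation}\label{e1.4}
|\{x\in\boz(z,R):\ \rho_R(x)<r\}|\le C\Big(\frac rR\Big)^\alpha R^n
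\qquad\text{for all } z\in\rn,\ 0<r\le R.
\end{equation}
\end{thm}

The proof shows that \eqref{e1.3} and \eqref{e1.4} are necessary on every bounded
domain. It uses no conformal maps. Let $\kappa(\boz)$ be the supremum of all
$\alpha\in[0,n]$ for which \eqref{e1.4} holds with some $C$. The next corollary is
immediate from Theorem \ref{t1.1} and the facts recalled after Definition \ref{d2.2}.

\begin{cor}\label{c1.1}
Let $\boz$ be a bounded finitely connected planar domain, or a bounded domain of
$\rn$ that is quasiconformally equivalent to a uniform domain.

(i) For $s\in(0,1]$ and $p\in(n/(n+s),n/s)$, $\boz$ is an
$\dot M^{s,p}_\ball$-extension domain if and only if it is a John domain and
$sp<\kappa(\boz)$.

(ii) If $\boz$ is a $W^{1,p}$-extension domain for one $p\in(1,n)$, then
$\kappa(\boz)>p$, and $\boz$ is a $W^{1,q}$-extension domain for all
$q\in(1,\kappa(\boz))$ and an $\dot H^{1,q}$-extension domain for all
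$q\in(n/(n+1),1]$.
\end{cor}

Every value $\kappa(\boz)\in[1,n]$ occurs; see Example \ref{x3.1}.

We now drop all assumptions on the bounded domain $\boz$. Haj\l asz, Koskela and
Tuominen \cite{hkt,hktb} proved that $W^{1,p}$-extension, $p>1$, is equivalent to a
measure density condition together with the coincidence of the Sobolev and Haj\l asz
spaces on $\boz$. Another criterion in terms of function spaces is proposed in
\cite{mm}. Bj\"orn and Shanmugalingam \cite{bs07} showed that measure density and a
Poincar\'e inequality on all balls are sufficient. For $p<n$ the latter is not
necessary, by Example \ref{x3.1}. On the other hand, the inner distance alone cannot
decide the question: Example \ref{x3.2} is a John domain with $\lambda(x,y)=|x-y|$
that is not an extension domain. We show that what matters is the size of the set
where the Poincar\'e inequality fails.

\begin{defn}\label{d1.2}
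Let $p\in(1,n)$. For $A>0$ and $0<r<R$, let $S_A(r,R)$ be the set of those $x\in\boz$
for which the inequality
\begin{equation}\label{e1.5}
\inf_{c\in\rr}\int_{\boz(x,r)}|u-c|^p\le Ar^p\int_{\boz(x,R)}|\nabla u|^p
\end{equation}
fails for some $u\in W^{1,p}(\boz)$. Let $\sigma_p(\boz)$ be the infimum of all
$\sigma\ge0$ for which there is a constant $C$ with the following property.
For every $\Lambda\ge2$ there is an $A>0$ such that, for all $z\in\rn$ and $r>0$,
the set $S_A(r,\Lambda r)\cap B(z,\Lambda r)$ can be covered by at most
$C\Lambda^\sigma$ balls of radius $r$.
\end{defn}

\begin{thm}\label{t1.2}
Let $p\in(1,n)$. A bounded domain $\boz\subset\rn$ is a $W^{1,p}$-extension domain
if and only if it supports the $(pn/(n-p),p)$-Sobolev-Poincar\'e imbedding and
$$\sigma_p(\boz)<n-p.$$
\end{thm}

For the necessity, we merge the functions that violate \eqref{e1.5} at many different
points into one bounded test function. For the sufficiency, we show that every
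exceptional point lies near a hole of $\boz$ of comparable size. This gives a weak
type estimate for a sharp maximal function. We pass to the strong type by averaging
Lipschitz truncations, an idea of Keith and Zhong \cite{kz08}; see also \cite{klvz}.

Section \ref{s2} contains the geometric notions and some auxiliary lemmas.
Theorem \ref{t1.1} is proved in Section \ref{s3}, which ends with the two examples,
and Theorem \ref{t1.2} in Section \ref{s4}.

\section{Preliminaries}\label{s2}

We put $L\equiv\diam\boz$ and $D(x,r)\equiv\{y\in\boz:\lambda(x,y)<r\}$. The notation
$a\ls b$ means $a\le Cb$, where $C$ may depend on $n,s,p$ and $\boz$ but not on the
functions, points and radii involved, and $a\sim b$ means $a\ls b\ls a$.
We denote by $\cm$ the uncentered Hardy-Littlewood maximal operator, applied to
functions on $\boz$ after extension by zero. The operator
$\cm_{p/2}g\equiv[\cm(g^{p/2})]^{2/p}$ is bounded on $L^p(\rn)$ for every $p>0$.
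We set $g=\infty$ on the exceptional null set in \eqref{e1.1}, so that no points
need to be excluded.

\begin{defn}\label{d2.1}
(i) $\boz$ is a {\it John domain} if there are $x_0\in\boz$ and $c>0$ such that each
$x\in\boz$ is joined to $x_0$ by a curve $\gamma$ in $\boz$, parametrized by arclength
from $x$, with $d(\gamma(t))\ge ct$.

(ii) $\boz$ has the {\it {\rm LLC(2)} property} if there is a $b\in(0,1]$ such that,
for all $z\in\rn$ and $r>0$, any two points of $\boz\setminus B(z,r)$ are joined by a
curve in $\boz\setminus B(z,br)$.
\end{defn}

The next notion is the separation property of \cite{bk95}, required for all pairs of
points and combined with a bound for the diameter.

\begin{defn}\label{d2.2}
$\boz$ has the {\it two-point separation property} if there is a constant $C_0$ such
that any $x,y\in\boz$ are joined by a curve $\gamma\subset\boz$ for which
$\diam\gamma\le C_0\lambda(x,y)$ and, for each $z\in\gamma$, the ball $B(z,C_0d(z))$
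meets every curve joining $x$ and $y$ in $\boz$.
\end{defn}

If $\boz$ is Gromov hyperbolic in the quasihyperbolic metric $|dz|/d(z)$, then its
quasihyperbolic geodesics have both properties. This follows from the Gehring-Hayman
and ball separation conditions \cite{bhk,bb03}. Quasiconformal images of uniform
domains are Gromov hyperbolic \cite{bhk}. These include the bounded finitely connected
planar domains, which are conformally equivalent to finitely connected circle domains.

We use the following results of Zhou \cite[Theorems 1.1 and 1.2(i), Section 2]{z1}.

\begin{lem}\label{l2.1}
Let $s\in(0,1]$ and $p\in(n/(n+s),n/s)$. John domains and bounded
$\dot M^{s,p}_\ball$-extension domains support \eqref{e1.2}. Every bounded domain that
supports \eqref{e1.2} has the {\rm LLC(2)} property.
\end{lem}

\begin{lem}\label{l2.2}
Assume that $\boz$ has the two-point separation and {\rm LLC(2)} properties. Then the
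curves of Definition \ref{d2.2} satisfy
\begin{equation}\label{e2.1}
\min\{|z-x|,|z-y|\}\le(C_0/b)\,d(z)\qquad\text{for all }z\in\gamma,
\end{equation}
and $\boz$ is a John domain.
\end{lem}

\begin{proof}
If \eqref{e2.1} failed, LLC(2) would give a curve from $x$ to $y$ that avoids
$B(z,C_0d(z))$. Inequality \eqref{e2.1} is the distance cigar condition, which for
bounded domains is equivalent to the John condition \cite[Section 2]{nv91}.
\end{proof}

We record three elementary facts. First, since $pn/(n-ps)>1$, H\"older's inequality
lets us absorb the mean in \eqref{e1.2}. So \eqref{e1.2} implies
\begin{equation}\label{e2.2}
\|f\|_{L^{pn/(n-ps)}(\boz)}\ls\|f\|_{\dot M^{s,p}_\ball(\boz)}
\qquad\text{if }|\{f\ne0\}|\le|\boz|/2.
\end{equation}
Second, $\lambda(x,y)=|x-y|$ when $|x-y|<d(x)$, and $\min\{1,\tau\}\le\tau^s$ for
$\tau\ge0$. Hence, if $f:\boz\to[0,1]$ is $1/t$-Lipschitz with respect to $\lambda$
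and vanishes outside $V$, then
\begin{equation}\label{e2.3}
t^{-s}\chi_V\in\cd^s_\ball(f).
\end{equation}
Third, we have De Giorgi's iteration lemma: if $\beta\in(0,1)$, $\mu_k\ge0$ and
\begin{equation}\label{e2.4}
\mu_{k+1}^{\beta}\le C2^{kn}\mu_k\qquad\text{for all }k\ge0,
\end{equation}
then $\mu_k\to0$, provided that $\mu_0$ is small enough in terms of $C$, $n$ and $\beta$.

The following lemma is a version for inner balls of the measure density theorem of
\cite{hkt}; compare \cite[Section 2]{grt1}.

\begin{lem}\label{l2.3}
If $\boz$ supports \eqref{e1.2}, then $L_1\equiv\sup\lambda<\infty$ and
\begin{equation}\label{e2.5}
|\boz(x,r)|\ge|D(x,r)|\gs r^n\qquad\text{for all }x\in\boz,\ 0<r\le2L_1.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $|D(x,r)|\le|\boz|/2$. Let $V_k\equiv D(x,(1+2^{-k})r/2)$ and
$\mu_k\equiv r^{-n}|V_k|$. There is a function $f:\boz\to[0,1]$ that equals $1$ on
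$V_{k+1}$, vanishes outside $V_k$ and is $2^{k+2}/r$-Lipschitz with respect to
$\lambda$. By \eqref{e2.2} and \eqref{e2.3}, $\mu_{k+1}^{1-sp/n}\ls2^{ksp}\mu_k$.
Since $\mu_k\ge r^{-n}|D(x,r/2)|>0$, the iteration lemma shows that $\mu_0\gs1$.
Therefore $|D(x,r)|\gs\min\{r^n,|\boz|\}$ for all $x$ and $r$. In particular, a maximal
$1$-separated subset of $(\boz,\lambda)$ is finite. Hence $L_1<\infty$, and
\eqref{e2.5} follows.
\end{proof}

The next lemma is known; see \cite{hktb,ks08,z2}. We include the argument for our
range of exponents.

\begin{lem}\label{l2.4}
If $\boz$ supports \eqref{e1.2}, then every $u\in\dot M^{s,p}(\boz)$ has an extension
$v$ with $\|v\|_{\dot M^{s,p}(\rn)}\ls\|u\|_{\dot M^{s,p}(\boz)}$.
\end{lem}

\begin{proof}
By \eqref{e2.5} and the Lebesgue density theorem, $|\partial\boz|=0$. Let
$h\in\cd^s(u)\cap L^p(\boz)$, $H\equiv h\chi_\boz+\cm_{p/2}h$ and
$\tau(x)\equiv\dist(x,\boz)$. Let $\{\varphi_Q\}$ be the usual partition of unity for
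the Whitney cubes $Q$ of $\rn\setminus\overline\boz$. By \eqref{e2.5} we can choose
points $x_Q\in\boz$, using one and the same point $x_*$ for all $Q$ with $\diam Q>L$,
such that $h(x_*)\ls H$ on $\{\tau\le7L\}$ and
$$|x-x_Q|\ls\tau(x),\quad h(x_Q)\ls H(x)\qquad
\text{whenever }\varphi_Q(x)\ne0\text{ and }\tau(x)\le7L.$$
Put $v\equiv u$ on $\boz$ and $v\equiv\sum_Qu(x_Q)\varphi_Q$ outside $\overline\boz$.
Then $v=u(x_*)$ on $\{\tau>6L\}$.

Let $x,y\notin\partial\boz$ and $\tau(y)\le\tau(x)\le7L$. If $|x-y|\ge\tau(x)/2$, then
$v(x)-v(y)$ is a convex combination of differences $u(x')-u(y')$ with
$|x'-y'|\ls|x-y|$, $h(x')\ls H(x)$ and $h(y')\ls H(y)$. If $|x-y|<\tau(x)/2$, fix
$Q_0$ with $\varphi_{Q_0}(x)\ne0$. Then
$$|v(x)-v(y)|\le\sum_Q|\varphi_Q(x)-\varphi_Q(y)|\,|u(x_Q)-u(x_{Q_0})|
\ls|x-y|\,\tau(x)^{s-1}[H(x)+H(y)].$$
Finally, if $\tau(x)>7L$ and $v(y)\ne v(x)$, then $|x-y|\ge L$ and
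$|v(y)-u(x_*)|\ls L^sH(y)$. In all cases \eqref{e1.1} holds for $v$ with $g=CH$.
\end{proof}

We also need the self-improvement of Aikawa's integral condition on a finite range of
scales. The use of a reverse H\"older inequality for this purpose goes back to Koskela
and Zhong \cite{kz03}.

\begin{lem}\label{l2.5}
Let $a\in(0,n)$, $0<r\le R$, $\emptyset\ne S\subset\rn$ and
$\delta(x)\equiv r+\dist(x,S)$. Assume that
\begin{equation}\label{e2.6}
\int_{B(y,t)}\delta(x)^{-a}\,dx\le Kt^{n-a}\qquad\text{for all }y\in S,\ r\le t\le R.
\end{equation}
Then every $r$-separated subset of $S$ contained in a ball of radius $R$ has at most
$C(R/r)^\sigma$ points, where $C$ and $\sigma\in(0,n-a)$ depend only on $n$, $a$ and $K$.
\end{lem}

\begin{proof}
We check that $w\equiv\min\{\delta,R\}^{-a}$ is an $A_1$ weight. Let $B=B(x,t)$. If
$\min\{\delta(x),R\}\ge2t$, then $w$ is comparable to a constant on $B$. Otherwise
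$\tau\equiv\min\{3t,R\}\in[r,R]$, and $w\ge\tau^{-a}$ on $B$. The part of $B$ where
$\dist(\cdot,S)<\tau/2$ is covered by $C(t/\tau)^n$ balls of radius $\tau$ centered on
$S$. On the rest of $B$ we have $w\le(\tau/2)^{-a}$. Since $w\le\delta^{-a}+R^{-a}$,
\eqref{e2.6} gives
$$\fint_Bw\le C\tau^{-a}\le C\inf_Bw.$$
By the reverse H\"older inequality \cite[Chapter V]{s93}, there is an $\epsilon>0$ with
$a(1+\epsilon)<n$ such that $\int_{B(z,2R)}w^{1+\epsilon}\le CR^{n-a(1+\epsilon)}$ for
all $z$. Since $w\ge(2r)^{-a}$ on $B(y,r/2)$ for each $y\in S$, the lemma follows with
$\sigma=n-a(1+\epsilon)$.
\end{proof}

\section{Proof of Theorem \ref{t1.1}}\label{s3}

\begin{proof}[Proof of Theorem \ref{t1.1}]
By Lemma \ref{l2.1}, each of (i), (ii) and (iii) implies \eqref{e1.2} and LLC(2).
So Lemmas \ref{l2.2}, \ref{l2.3} and \ref{l2.4} apply throughout, and $\boz$ is a John
domain. Since $\rho_R\equiv\infty$ for $R\ge L_1$, only $R<L_1$ matters in
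\eqref{e1.3} and \eqref{e1.4}. Note also that $\rho_R>0$ and that the sets
$\{\rho_R<r\}$ are open.

\medskip
(i)$\Rightarrow$(ii). Let $\{x_1,\dots,x_N\}$ be a maximal subset of $\boz(z,R)$ that
is $R/4$-separated with respect to $\lambda$. The sets $D(x_i,R/8)$ are disjoint and lie
in $B(z,2R)$, so $N\ls1$ by \eqref{e2.5}. Put
$$f_i\equiv(1-2\lambda(\cdot,x_i)/R)_+.$$
By \eqref{e2.3} and (i), there are $h_i\in\cd^s(f_i)$ with
$\|h_i\|^p_{L^p(\boz)}\ls R^{n-sp}$.

Let $x\in\boz(z,R)$ and suppose that $t\equiv2\rho_R(x)\le R/8$. Choose $i$ with
$\lambda(x,x_i)<R/4$, and $y\in\boz$ with $|x-y|<t$ and $\lambda(x,y)>R$. Then
$f_i\ge1/4$ on $D(x,t)$ and $f_i=0$ on $D(y,t)$. Hence
$$1/4\le(3t)^s[h_i(x')+h_i(y')]\qquad\text{for }x'\in D(x,t),\ y'\in D(y,t).$$
It follows that $h_i\gs t^{-s}$ on at least one of these two sets. Both lie in
$B(x,2t)$ and have measure $\gs t^n$. Thus $t^{-s}\ls\cm_{p/2}h_i(x)$. We conclude that
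$$\rho_R^{-sp}\ls R^{-sp}+\sum_{i=1}^N(\cm_{p/2}h_i)^p\qquad\text{on }\boz(z,R),$$
and integration gives \eqref{e1.3}.

\medskip
(ii)$\Rightarrow$(iii). We may assume that $r\le R/10$ and that
$S\equiv\{x\in\boz:\rho_R(x)<r\}$ is not empty. Let $\delta\equiv r+\dist(\cdot,S)$.
For each $x\in S$ there is a $y\in\boz$ with $|x-y|<r$ and $\lambda(x,y)>R$. Every
point of $\boz$ has inner distance greater than $R/2$ from $x$ or from $y$. Therefore
\begin{equation}\label{e3.1}
\rho_t\le\rho_{R/2}\le\delta\quad\text{on }\boz\qquad\text{for all }t\le R/2.
\end{equation}

Now let $y\in S$, $r\le t\le R/10$ and $x\in B(y,t)$. Put $\tau\equiv\delta(x)\le2t$
and choose $x'\in S$ with $|x-x'|<\tau$. The set $\boz(x',\tau)$ has measure
$\gs\tau^n$ and lies in $B(x,2\tau)\cap B(y,5t)$. On this set $\rho_{5t}\le2\tau$, by
\eqref{e3.1}. Hence
$$\delta(x)^{-s}\ls\cm_{p/2}\big(\rho_{5t}^{-s}\chi_{\boz(y,5t)}\big)(x).$$
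Together with \eqref{e1.3}, this gives \eqref{e2.6} with $a=sp$, with $R/10$ in place of
$R$, and with $K$ independent of $r$ and $R$. By Lemma \ref{l2.5}, $S\cap B(z,R)$ is
covered by $C(R/r)^\sigma$ balls of radius $r$. This proves \eqref{e1.4} with
$\alpha=n-\sigma>sp$.

\medskip
(iii)$\Rightarrow$(i). Let $g\in\cd^s_\ball(u)\cap L^p(\boz)$. By Lemma \ref{l2.4}, it
is enough to find an element of $\cd^s(u)$ with $L^p$ norm $\ls\|g\|_{L^p(\boz)}$.

Cover $\boz$ by balls $B_i=B(z_i,r_i)$ with $r_i=d(z_i)/20$ such that the balls
$\frac15B_i$ are disjoint. The $B_i$ have bounded overlap. If $B_i\cap B_k\ne\emptyset$,
then $r_k\le\frac{21}{19}r_i$, and \eqref{e1.1} holds for all $x,y\in B_i\cup B_k$.
Choose $x_i\in B_i$ with
$$g_i\equiv g(x_i)\le\Big(\fint_{B_i}g^{p/2}\Big)^{2/p}.$$
By H\"older's inequality and the bounded overlap,
\begin{equation}\label{e3.2}
\sum_ig_i^pr_i^n\ls\|g\|^p_{L^p(\boz)}.
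\end{equation}

Fix $x,y\in\boz$ with $t\equiv|x-y|\ge\frac12\max\{d(x),d(y)\}$; for all other pairs
\eqref{e1.1} already holds. Let $\gamma$ be the curve of Definition \ref{d2.2}. If
$z\in B_i\cap\gamma$, then
$$r_i\sim d(z)\le d(x)+\diam\gamma\ls\lambda(x,y).$$
By this and \eqref{e2.1}, there is a constant $C_1\ge1$ such that every $B_i$ meeting
$\gamma$ satisfies $R_i\equiv r_i/C_1<\lambda(x,y)$, and $C_1B_i$ contains $x$ or $y$.
Among these balls choose a chain of distinct balls in which consecutive balls
intersect, the first contains $x$ and the last contains $y$. Applying \eqref{e1.1}
along the corresponding points $x_i$, we get
\begin{equation}\label{e3.3}
|u(x)-u(y)|\ls t^s[g(x)+g(y)]+\Sigma(x)+\Sigma(y),
\end{equation}
where, for $w\in\{x,y\}$, $\Sigma(w)$ is the sum of $r_i^sg_i$ over all $i$ with
$w\in C_1B_i$ and $R_i<\lambda(x,y)$.

For each $j\in\zz$, only boundedly many terms of $\Sigma(x)$ satisfy
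$2^jt<R_i\le2^{j+1}t$. Those with $j<0$ contribute at most $Ct^s\cm_{p/2}g(x)$ in total.
For a term with $j\ge0$, the inequality $\lambda(x,y)>R_i$ gives
$\rho_{R_i}(x)\le t<2^{-j}R_i$. So $x$ belongs to
$$E_{i,j}\equiv\{w\in\boz\cap C_1B_i:\ \rho_{R_i}(w)<2^{-j}R_i\}.$$
Consequently $\Sigma(x)\ls t^sh(x)$, and likewise $\Sigma(y)\ls t^sh(y)$, where
$$h\equiv\cm_{p/2}g+\sum_{j\ge0}2^{js}h_j,\qquad h_j\equiv\sup_ig_i\chi_{E_{i,j}}.$$
The function $h$ does not depend on $x$ and $y$, so $C(g+h)\in\cd^s(u)$ by \eqref{e3.3}.

Since $C_1B_i$ is covered by boundedly many balls of radius $R_i$, \eqref{e1.4} gives
$|E_{i,j}|\ls2^{-j\alpha}r_i^n$. Hence, by \eqref{e3.2},
$$\|2^{js}h_j\|^p_{L^p(\boz)}\le2^{jsp}\sum_ig_i^p|E_{i,j}|
\ls2^{-j(\alpha-sp)}\|g\|^p_{L^p(\boz)}.$$
We sum the norms if $p\ge1$, and their $p$-th powers if $p<1$. As $\alpha>sp$, we
obtain $\|h\|_{L^p(\boz)}\ls\|g\|_{L^p(\boz)}$, which proves (i).
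\end{proof}

Domains like those in the first example below appear in \cite{kyz10,grt1}, and like
that in the second in \cite{k99}.

\begin{ex}\label{x3.1}
Let $K\subset[-1/2,1/2]^{n-1}$ be compact and nonempty, put
$\psi(x')\equiv\min\{1,2\dist(x',K)\}$, and let
$$\boz\equiv(-2,2)^n\setminus\{(x',x_n):\ x'\in[-1,1]^{n-1},\ |x_n|\le\psi(x')\}.$$
Stretching vertical segments affinely maps the uniform domain
$(-2,2)^n\setminus[-1,1]^n$ onto $\boz$. This map is bi-Lipschitz for the inner
distances. So it is quasiconformal, and $\boz$ is a John domain.
For $k\in K$ and small $\epsilon>0$, the points $(k,\pm\epsilon)$ have inner distance
greater than $2$. On the other hand, $\lambda(x,y)\ls|x-y|$ unless
$|x-y|\gs\dist(x,K\times\{0\})$. Thus
$$\rho_R(x)\sim\min\{R,\dist(x,K\times\{0\})\}\qquad\text{for }R\le1.$$
It follows that $\kappa(\boz)=n-\dim_AK$, where $\dim_A$ is the Assouad dimension.
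Also, for small $r<R$, \eqref{e1.5} fails with every $A$ at the points of $\boz$ within
distance $r$ of $K\times\{0\}$.
\end{ex}

\begin{ex}\label{x3.2}
Let $p\in(1,n)$, and let $\{y_i\}$ be dense in the disk
$F\equiv\{x:|x|\le1,\ x_n=0\}$. Choose $t_i>0$ with $\sum_it_i^{n-p}$ small, and put
$$\boz\equiv B(0,2)\setminus\Big(F\setminus\bigcup_iB(y_i,t_i)\Big).$$
This is a John domain with $\lambda(x,y)=|x-y|$, so it satisfies \eqref{e1.3}. The
function $\psi(x)\equiv\sup_i\min\{1,(2-|x-y_i|/t_i)_+\}$ has small norm in
$W^{1,p}(\rn)$, so its trace on $F$ is not identically $1$. Therefore
$\chi_{\{x_n>0\}}(1-|x|)_+(1-\psi(x))$ belongs to $W^{1,p}(\boz)$ but has different
traces on the two sides of $F$. It has no extension in $W^{1,p}(\rn)$. Hence the
separation hypothesis cannot be omitted from Theorem \ref{t1.1}.
\end{ex}

\section{Proof of Theorem \ref{t1.2}}\label{s4}

In this section $s=1$ and $p\in(1,n)$. Both conditions in Theorem \ref{t1.2} imply the
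Sobolev-Poincar\'e imbedding, so we assume it throughout. Then
$\dot W^{1,p}(\boz)=W^{1,p}(\boz)$ as sets, \eqref{e2.2} and \eqref{e2.5} hold, and
\begin{equation}\label{e4.1}
\|u-u_\boz\|_{L^p(\boz)}\ls\|\nabla u\|_{L^p(\boz)}.
\end{equation}

We need three lemmas. The first says that the imbedding gives a local Poincar\'e
inequality for functions with small support. It combines De Giorgi's iteration with
Maz'ya's truncation method.

\begin{lem}\label{l4.1}
There is an $\eta>0$ with the following property. If $x\in\boz$, $0<R\le2L$,
$0\le w\in W^{1,p}(\boz)$ and $|\{w>0\}\cap B(x,R)|\le\eta R^n$, then
$$\int_{\boz(x,R/2)}w^p\ls R^p\int_{\boz(x,R)}|\nabla w|^p.$$
\end{lem}

\begin{proof}
We require that $\eta(2L)^n\le|\boz|/2$. Assume first that $w\le1$. Put
$R_k\equiv(1+2^{-k})R/2$, $t_k\equiv1-2^{-k}$,
$$E\equiv R^{p-n}\int_{\boz(x,R)}|\nabla w|^p\quad\text{and}\quad
\mu_k\equiv R^{-n}|\{w>t_k\}\cap B(x,R_k)|.$$
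Let $\varphi_k$ be a $2^{k+2}/R$-Lipschitz cutoff function that equals $1$ on
$B(x,R_{k+1})$ and vanishes outside $B(x,R_k)$. Applying \eqref{e2.2} to
$\varphi_k\min\{1,2^{k+1}(w-t_k)_+\}$, we get
$$\mu_{k+1}^{1-p/n}\ls2^{kp}(E+\mu_k).$$
If $\mu_k>E$ for all $k$, then \eqref{e2.4} holds, and $\mu_k\to0$ when $\eta$ is small.
So in any case $\inf_k\mu_k\le E$, which gives
$$|\{w=1\}\cap B(x,R/2)|\le R^p\int_{\boz(x,R)}|\nabla w|^p.$$
For general $w$, apply this to $\min\{1,(2^{-j}w-1)_+\}$. We obtain
$$2^{jp}|\{w\ge2^{j+1}\}\cap B(x,R/2)|
\le R^p\int_{\boz(x,R)\cap\{2^j<w<2^{j+1}\}}|\nabla w|^p.$$
Summation over $j\in\zz$ completes the proof.
\end{proof}

We fix such an $\eta$, so small that also $|\boz(x,t)|>\eta t^n$ for $x\in\boz$ and
$t\le2L$. The second lemma shows that near an exceptional point $\boz$ splits into two
weakly connected parts, both of which are visible at all intermediate scales.

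\begin{lem}\label{l4.2}
There is a constant $C_2$ with the following property. Let $\Lambda\ge4$,
$R=\Lambda r\le2L$, $A\ge C_2\Lambda^p$ and $x\in S_A(r,R)$. Then there is an
$f\in W^{1,p}(\boz)$ such that $0\le f\le1$,
\begin{equation}\label{e4.2}
\int_{\boz(x,R)}|\nabla f|^p\le C_2r^{n-p}/A,
\end{equation}
and, for all $t\in[4r,R]$,
\begin{equation}\label{e4.3}
|\{f=0\}\cap B(x,t)|\ge\eta t^n,\qquad|\{f=1\}\cap B(x,t)|\ge\eta t^n.
\end{equation}
\end{lem}

\begin{proof}
Choose $u\in W^{1,p}(\boz)$ with
$$\inf_c\int_{\boz(x,r)}|u-c|^p=r^n,\qquad\int_{\boz(x,R)}|\nabla u|^p<r^{n-p}/A.$$
Let $B\equiv B(x,2r)$. There are real numbers $\alpha$ and $\beta$ such that
\begin{align*}
|\{u<\alpha\}\cap B|&\le\eta(2r)^n\le|\{u\le\alpha\}\cap B|,\\
|\{u>\beta\}\cap B|&\le\eta(2r)^n\le|\{u\ge\beta\}\cap B|.
\end{align*}
We have $|u-\alpha|\le(\beta-\alpha)_++(u-\beta)_++(\alpha-u)_+$. Applying Lemma
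\ref{l4.1} on $B$ to the last two terms, we find $1\ls(\beta-\alpha)_+^p+1/A$. So
$\tau\equiv(\beta-\alpha)/3\gs1$ if $C_2$ is large. Then
$$f\equiv\min\{1,(u-\alpha-\tau)_+/\tau\}$$
satisfies \eqref{e4.2}. Suppose that the second inequality in \eqref{e4.3} fails for some
$t\in[4r,R]$. Then Lemma \ref{l4.1} applies to $(u-\beta+\tau)_+$ on $B(x,t)$, and
$$\tau^p\eta(2r)^n\le\int_{\boz(x,t/2)}(u-\beta+\tau)_+^p\ls\Lambda^pr^n/A\le r^n/C_2.$$
This is impossible for large $C_2$. The first inequality follows in the same way from
$(\alpha+\tau-u)_+$.
\end{proof}

For the third lemma, define
$$u^\sharp(x)\equiv\sup_{0<r\le2L}\frac1r\fint_{\boz(x,r)}|u-u_{\boz(x,r)}|,
\qquad x\in\boz.$$
This operator is subadditive. By \eqref{e2.5} and the usual telescoping argument at
Lebesgue points,
\begin{equation}\label{e4.4}
Cu^\sharp\in\cd^1(u),\qquad\text{and}\qquad
u^\sharp\ls\cm h\quad\text{for every }h\in\cd^1(u).
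\end{equation}

\begin{lem}\label{l4.3}
Assume that there is a constant $K$ such that
\begin{equation}\label{e4.5}
t^p|\{u^\sharp>t\}|\le K\|\nabla u\|_{L^p(\boz)}^p
\qquad\text{for all }u\in W^{1,p}(\boz),\ t>0.
\end{equation}
Then $\|u^\sharp\|_{L^p(\boz)}\le C\|\nabla u\|_{L^p(\boz)}$ for all
$u\in W^{1,p}(\boz)$.
\end{lem}

\begin{proof}
For $j\in\zz$, let $U_j\equiv\{u^\sharp>2^j\}$ and $e_j\equiv2^{jp}|U_j|$. By
\eqref{e4.5}, the sequence $e=(e_j)$ is bounded. By \eqref{e4.4} and McShane's extension
theorem, there is a $C2^j$-Lipschitz function $u_j$ on $\rn$ that equals $u$ almost
everywhere on $\boz\setminus U_j$. Then $\nabla u_j=\nabla u$ almost everywhere on that
set. Since $2^j<u^\sharp$ on $U_j$, we also have $Cu^\sharp\chi_{U_j}\in\cd^1(u-u_j)$.

Let $N$ be a large integer; the constants $C$ below do not depend on it. Fix $j$ and put
$$v\equiv\frac1N\sum_{i=N+1}^{2N}u_{j+i},\qquad
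v'\equiv\frac1N\sum_{i=N+1}^{2N}u_{j-i},\qquad w\equiv v-v'.$$
Then $u=v'+(u-v)+w$. We estimate the three terms in turn.

First, $(v')^\sharp\le C2^{j-N}\le2^j/3$ for large $N$.

Second, $Cu^\sharp\chi_{U_{j+N}}\in\cd^1(u-v)$. By \eqref{e4.4} and the weak type $(1,1)$
of $\cm$,
$$2^{jp}|\{(u-v)^\sharp>2^j/3\}|\le C2^{j(p-1)}\int_{U_{j+N}}u^\sharp
\le C\sum_{i\ge N}2^{-i(p-1)}e_{j+i}.$$

Third, almost everywhere on $\boz$,
$$|\nabla w|\le|\nabla u|\chi_{U_{j-2N}\setminus U_{j+2N}}
+\frac CN\sum_{|i|\le2N}2^{j+i}\chi_{U_{j+i}}.$$
At each point the last sum is at most twice its largest term. So \eqref{e4.5}, applied
to $w$, gives
$$2^{jp}|\{w^\sharp>2^j/3\}|\le CK\beta_j+CKN^{-p}\sum_{|i|\le2N}e_{j+i},\qquad
\beta_j\equiv\int_{U_{j-2N}\setminus U_{j+2N}}|\nabla u|^p.$$

Altogether $e\le CK\beta+\nu*e$, where $\nu$ is a nonnegative sequence with
$$\|\nu\|_{\ell^1}\le CKN^{1-p}+C2^{-N(p-1)}.$$
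As $p>1$, we can fix $N$ such that $\|\nu\|_{\ell^1}\le1/2$. We iterate the inequality.
Since $e$ is bounded, the remainder $\nu^{*m}*e$ tends to zero, and so
$e\le CK\sum_{m\ge0}\nu^{*m}*\beta$. Finally,
$\sum_j\beta_j\le4N\|\nabla u\|^p_{L^p(\boz)}$, whence
$$\|u^\sharp\|^p_{L^p(\boz)}\le2^p\sum_je_j\le CKN\|\nabla u\|^p_{L^p(\boz)}.$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
{\it Necessity.} Let $\boz$ be an extension domain. In Definition \ref{d1.2} it is enough
to treat $\Lambda\ge20$. Take $A\equiv C_3\Lambda^{np}$ with $C_3$ large, and write
$R=\Lambda r$. If $R>L$, then $S_A(r,R)=\emptyset$ by \eqref{e4.1}. So let $R\le L$, and
let $S=\{x_1,\dots,x_N\}$ be a maximal $r$-separated subset of
$S_A(r,R)\cap B(z,R/20)$, which we may assume to be nonempty. Trivially $N\ls\Lambda^n$.
It suffices to prove that $N\ls\Lambda^\sigma$ with a fixed $\sigma<n-p$.

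Let $f_j$ be the function given by Lemma \ref{l4.2} at $x_j$. For $\xi\in\{0,1\}^N$,
define the complex-valued function
$$F_\xi\equiv\exp\Big(\pi\sqrt{-1}\sum_{j=1}^N\xi_jf_j\Big).$$
Fix $y\in S$ and $t\in[r,R/20]$. Let $\varphi$ be a $1/t$-Lipschitz cutoff function that
equals $1$ on $B(y,11t)$ and vanishes outside $B(y,12t)$. The latter ball lies in every
$B(x_j,R)$. By \eqref{e4.2} and $|F_\xi|=1$,
$$\|\nabla(\varphi F_\xi)\|^p_{L^p(\boz)}\ls t^{n-p}+N^pr^{n-p}/A\ls t^{n-p}.$$
Extending the real and imaginary parts, we find $h_\xi\in\cd^1(\varphi F_\xi)$ with
$\|h_\xi\|^p_{L^p(\boz)}\ls t^{n-p}$. The average $h\equiv2^{-N}\sum_\xi h_\xi$ satisfies
the same bound.

Suppose that $x',y'\in\boz(y,11t)$, and that $f_j(x')=0$ and $f_j(y')=1$ for some $j$.
Changing $\xi_j$ leaves $F_\xi(x')$ unchanged and reverses the sign of $F_\xi(y')$. So
the average of $|F_\xi(x')-F_\xi(y')|$ over $\xi$ is at least $1$, and
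\begin{equation}\label{e4.6}
1\le|x'-y'|\,[h(x')+h(y')].
\end{equation}
Let $\delta\equiv r+\dist(\cdot,S)$ and $x\in B(y,t)$, and let $x_j$ be a point of $S$
nearest to $x$. Then $4r\le4\delta(x)\le8t\le R$, and
$$B(x_j,4\delta(x))\subset B(x,5\delta(x))\subset B(y,11t).$$
By \eqref{e4.3} and \eqref{e4.6}, $h\gs1/\delta(x)$ on a subset of $B(x,5\delta(x))$ of
measure $\gs\delta(x)^n$. Thus $1/\delta\ls\cm h$ on $B(y,t)$, and
$$\int_{B(y,t)}\delta^{-p}\ls t^{n-p},$$
with a constant independent of $\Lambda$. Lemma \ref{l2.5}, with $a=p$ and with $R/20$ in
place of $R$, gives the required bound for $N$.

\medskip
{\it Sufficiency.} Assume that $\sigma_p(\boz)<n-p$. By \eqref{e4.4} and Lemmas
\ref{l4.3} and \ref{l2.4}, it is enough to prove \eqref{e4.5}. We do this in three steps.

\smallskip
{\it Step 1. A recursion between scales.} Let $\Lambda\ge10n$ and
$r_k\equiv2L\Lambda^{-k}$. For $u\in W^{1,p}(\boz)$ and $x\in\boz$, put
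$$a_k(x)\equiv\frac1{r_k}\inf_c\Big(r_k^{-n}\int_{\boz(x,r_k)}|u-c|^p\Big)^{1/p},\qquad
b_k(x)\equiv\Big(r_k^{-n}\int_{\boz(x,r_k)}|\nabla u|^p\Big)^{1/p}.$$
Let $k\ge1$, let $c$ realize the infimum in $a_{k-1}(x)$, and put
$\tau\equiv\eta^{-1/p}r_{k-1}a_{k-1}(x)$. By Chebyshev's inequality, Lemma \ref{l4.1}
applies to $w\equiv(|u-c|-\tau)_+$ on $B(x,r_{k-1})$. Since $|u-c|\le\tau+w$, we obtain
\begin{equation}\label{e4.7}
a_k\le C_4\Lambda a_{k-1}+C\Lambda^{1+n/p}b_{k-1},
\end{equation}
where $C_4\ge1$ is independent of $\Lambda$.

Let $\sigma<n-p$ and $C$ be as in Definition \ref{d1.2}, and put
$\theta\equiv C\Lambda^{\sigma-n}$. Fix $\Lambda$ so large that
\begin{equation}\label{e4.8}
\theta(2C_4\Lambda)^p\le1/2.
\end{equation}
From now on, constants may depend on $\Lambda$. Take the corresponding $A$, and define
the open sets
$$S_k\equiv S_A(r_k,r_{k-1}),\qquad T_{m,j}\equiv S_{m+1}\cap\dots\cap S_{m+j},\qquad
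T_{m,0}\equiv\boz.$$
Using the covering property $j$ times, we get
\begin{equation}\label{e4.9}
|T_{m,j}\cap B(z,r_m)|\le\theta^j|B(z,r_m)|\qquad\text{for all }z\in\rn,\ m,j\ge0.
\end{equation}
We apply \eqref{e4.7} on $S_k$ and \eqref{e1.5} outside $S_k$. This gives
$a_k\le A'b_{k-1}+C_4\Lambda\chi_{S_k}a_{k-1}$, where $A'$ depends on $A$. By iteration,
for $0\le m\le k$,
\begin{equation}\label{e4.10}
a_k\le A'\sum_{j=0}^{k-m-1}(C_4\Lambda)^j\chi_{T_{k-j,j}}b_{k-j-1}
+(C_4\Lambda)^{k-m}\chi_{T_{m,k-m}}a_m.
\end{equation}

\smallskip
{\it Step 2. Exceptional points lie near holes.} We claim that there are $A_1\ge A$ and
$\epsilon>0$ with the following property: if $k\ge1$ and $x\in S_{A_1}(r_k,r_{k-1})$,
then $B(x,5nr_k)$ contains a ball of radius $\epsilon r_k$ that lies in
$$H_k\equiv\{y\in\rn:\ \epsilon r_k\le\dist(y,\boz)\le5nr_k\}.$$

Let $J\ge1$ and $A_1\ge\max\{A,C_2\Lambda^p\}$, to be chosen below. Let $f$ be the
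function of Lemma \ref{l4.2} at $x$, and let $Q$ be the cube with center $x$ and side
$8r_k$. In this step, $a_i$ and $b_i$ are formed from $f$. On $\boz\cap Q$ we have
$a_k\ls1/r_k$ and, by \eqref{e4.2}, $b_i^p\le C_2r_i^{-n}r_k^{n-p}/A_1$ for $i\ge k$.
We use \eqref{e4.10} between the levels $k$ and $k+J$, together with \eqref{e4.9} and
\eqref{e4.8}, to obtain
\begin{equation}\label{e4.11}
\int_{\boz\cap Q}a_{k+J}^p\le\Big(\frac{C(J,A)}{A_1}+C2^{-J}\Big)r_k^{n-p}.
\end{equation}
Here $C(J,A)$ does not depend on $A_1$. The constant $C$, and the implicit constants in
the rest of this step, depend on neither $J$ nor $A_1$.

Divide $Q$ into congruent cubes $P$ with centers $z_P$ and side
$\ell\in[r_{k+J}/(8n),r_{k+J}/(4n)]$. Suppose that every ball $B(z_P,\ell/4)$ meets
$\boz$. Then $|\boz\cap P|\gs\ell^n$ by \eqref{e2.5}. Let $m_P$ be the mean of $f$ on
$\boz\cap P$. If $P$ and $P'$ share a face, then $P\cup P'\subset B(y,r_{k+J})$ for every
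$y\in P$. Therefore
$$\ell^n|m_P-m_{P'}|^p+\int_{\boz\cap P}|f-m_P|^p\ls\ell^p\int_{\boz\cap P}a_{k+J}^p.$$
The discrete Poincar\'e inequality on a cubical grid with $8r_k/\ell$ points on each side
reads
$$\inf_c\sum_P|m_P-c|^p\ls(r_k/\ell)^p\sum_{P,P'}|m_P-m_{P'}|^p,$$
where the last sum runs over pairs that share a face. We combine these two estimates with
\eqref{e4.3} for $t=4r_k$ and get
$$r_k^n\ls\inf_c\int_{\boz\cap Q}|f-c|^p\ls r_k^p\int_{\boz\cap Q}a_{k+J}^p.$$
This contradicts \eqref{e4.11} if first $J$ and then $A_1$ are chosen large enough. These
choices do not depend on $x$ and $k$. Hence some ball $B(z_P,\ell/4)$ misses $\boz$, and
the claim holds with $\epsilon\equiv\Lambda^{-J}/(64n)$.

We now replace $A$ by $A_1$. The sets $S_k$ can only shrink, so \eqref{e4.9} remains
true, and \eqref{e4.10} holds with a new $A'$ and the same $C_4$. From here on, constants
may also depend on $A_1$ and $\epsilon$.

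\smallskip
{\it Step 3. The weak type estimate.} Let $u\in W^{1,p}(\boz)$. By \eqref{e4.1},
$a_0\ls b_{-1}$. So \eqref{e2.5} and \eqref{e4.10} with $m=0$ give
\begin{equation}\label{e4.12}
u^\sharp\le C\sup_{k\ge0}a_k\le C_5\sum_{j\ge0}(C_4\Lambda)^jG_j,\qquad
G_j\equiv\sup_{m\ge0}\chi_{T_{m,j}}b_{m-1}.
\end{equation}
For $t>0$, let $V_t\equiv\{y\in\rn:\cm(|\nabla u|^p)(y)>t^p/|B(0,1)|\}$. If
$b_{m-1}(x)>t$, then $B(x,r_{m-1})\subset V_t$. We claim that
\begin{equation}\label{e4.13}
|\{G_j>t\}|\ls\theta^j|V_t|\ls\theta^jt^{-p}\|\nabla u\|^p_{L^p(\boz)}.
\end{equation}
The second inequality is the weak type $(1,1)$ of $\cm$, and the first is clear for $j=0$.

Let $j\ge1$, and let $Z_m$ be a maximal $r_m$-separated subset of
$T_{m,j}\cap\{b_{m-1}>t\}$. By \eqref{e4.9},
$$|\{G_j>t\}|\ls\theta^j\sum_{m\ge0}r_m^n\,\#Z_m.$$
Every $x\in Z_m$ belongs to $S_{m+1}$. By Step 2 and $5nr_{m+1}\le r_m/2$, the ball
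$B(x,r_m/2)$ contains a ball of radius $\epsilon r_{m+1}$ that lies in
$H_{m+1}\cap V_t$. The balls $B(x,r_m/2)$, $x\in Z_m$, are disjoint. Hence
$$r_m^n\,\#Z_m\ls|H_{m+1}\cap V_t|.$$
The sets $H_m$ have bounded overlap, so summation over $m$ proves \eqref{e4.13}.

By \eqref{e4.12}, at each point where $u^\sharp>2C_5t$ we have
$G_j>t(2C_4\Lambda)^{-j}$ for some $j$. Therefore, by \eqref{e4.13} and \eqref{e4.8},
$$t^p|\{u^\sharp>2C_5t\}|
\ls\sum_{j\ge0}\big[\theta(2C_4\Lambda)^p\big]^j\,\|\nabla u\|^p_{L^p(\boz)}
\le2\|\nabla u\|^p_{L^p(\boz)}.$$
This is \eqref{e4.5}, and Theorem \ref{t1.2} is proved.
\end{proof}

\end{document}
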